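# Large deviations for eigenvalue statistics of non-Gaussian sample covariance matrices and applications

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute large deviation probabilities at speed $n^2$ for the spectrum of a sample covariance matrix built from bounded i.i.d. variables with an arbitrary, possibly discrete, law. For a white population with $p$ proportional to $n$, we find the exact tail exponent of smooth linear spectral statistics on a fixed interval around their limits. The rate function is the sum of a universal logarithmic energy and the rate function of the empirical variance of the entries. The same result holds for Wigner matrices, including random sign matrices. When $p/n\to\infty$ at any speed, we prove a full large deviation principle for the spectral distribution with a general population covariance matrix. As applications, we obtain explicit tail exponents for truncated versions of two classical test statistics.

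## 1. Introduction

Let $\mathbf X=(X_{ij})$ be a $p\times n$ matrix of i.i.d. real variables with mean zero and variance one, and let $\boldsymbol\Sigma_p$ be a population covariance matrix. The sample covariance matrix of $\boldsymbol\Sigma_p^{1/2}\mathbf X$ has the same non-zero eigenvalues as $\underline{\mathbf S}_n=n^{-1}\mathbf X^\top\boldsymbol\Sigma_p\mathbf X$. When $p\gg n$, one works with
$$\mathbf A_n=\frac{\mathbf X^\top\boldsymbol\Sigma_p\mathbf X-(\operatorname{tr}\boldsymbol\Sigma_p)\mathbf I_n}{\sqrt{n\operatorname{tr}\boldsymbol\Sigma_p^2}}.$$
Many test statistics are linear spectral statistics (LSS) $n^{-1}\sum_i f(\lambda_i)$ of these matrices.

The fluctuations of an LSS on the scale $1/n$ are well understood. Bai and Silverstein (2004) proved a central limit theorem (CLT) for $p$ proportional to $n$. For $p/n\to\infty$, Chen and Pan (2015) and Bao (2015) treated $\boldsymbol\Sigma_p=\mathbf I_p$, and Qiu, Li and Yao (2021) treated general $\boldsymbol\Sigma_p$ under $n^2/p=O(1)$. Ding and Wang (2023) and Yin (2024) relaxed the growth condition. These theorems do not reach deviations of order one, which govern the exponential size of a p-value under a fixed alternative.

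For bounded entries, such deviations have probability at most $e^{-an^2}$ (Guionnet and Zeitouni, 2000). The exact exponent is known for Gaussian entries, where the eigenvalues have an explicit density; see Ben Arous and Guionnet (1997), Hiai and Petz (1998) and, for $p\gg n$, Jiang and Li (2015). It is also known, at slower speeds, for heavier tails (Bordenave and Caputo, 2014; Groux, 2017) and for sparse matrices (Augeri, 2025). Guionnet and Husson (2020) treated the largest eigenvalue of sign matrices. For the spectral distribution of a dense matrix with bounded entries, even $\pm1$ entries, finding the exponent is a well-known open problem; see Guionnet (2022). We know of no earlier evaluation of it for a general bulk statistic.

We solve this problem near the limiting law when $p$ is proportional to $n$ and $\boldsymbol\Sigma_p=\mathbf I_p$, and also for Wigner matrices (Theorem 3.1). A change in the *shape* of the spectrum costs exactly what it costs for Gaussian entries. The law of the entries affects only the cost of a change of *scale*. This formula fails far from the limiting law, and the global problem in this regime remains open. When $p/n\to\infty$, we obtain the full large deviation principle (LDP), with general $\boldsymbol\Sigma_p$ (Theorem 3.2).

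To prove Theorem 3.1, we tilt the law of the entries by the statistic and treat the result as a spin system. The tilt changes the conditional law of each entry by a non-vanishing amount, so comparison of finitely many moments does not suffice. We prove a Poincaré inequality for the tilted law, and then remove four rows and columns to show that the field acting on an entry is conditionally Gaussian. This gives a closed equation for the spectrum.

Several tools come from earlier work. For $\pm1$ spins, Poincaré inequalities of this kind are due to Adhikari et al. (2024) and Anari et al. (2024). Our proof uses the Bochner identity of Boudou et al. (2006), a method that has also been applied to the Sherrington–Kirkpatrick model. Our CLT for bilinear forms uses a Stein kernel built as in Courtade, Fathi and Pananjady (2019); compare Jiang, Lee and Vempala (2020) for log-concave vectors. The transport argument in Section 5.6 follows Ledoux and Popescu (2009).

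Section 2 introduces the rate functions, Section 3 states the results, and Section 4 gives the applications. Proofs are in Sections 5 and 6 and the appendices.

We write $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_{\rm tr}$ for the spectral, Frobenius and trace norms, and $\nu_k=\mathbb EX_{11}^k$. We put $\phi[x,y]=(\phi(x)-\phi(y))/(x-y)$, with $\phi[x,x]=\phi'(x)$. Constants $C$ may change from line to line.

## 2. Preliminaries

Let $F^{\mathbf B}$ be the empirical spectral distribution (ESD) of $\mathbf B$. We metrize weak convergence by $d(\mu,\mu')=\sup|\int g\,d(\mu-\mu')|$, where $g$ has Lipschitz constant and total variation at most one. The quadratic Wasserstein distance is $W_2$. For the theorems of Varadhan and Bryc and the contraction principle, see Dembo and Zeitouni (1998).

We treat two models together.

- **Model (S).** Here $\boldsymbol\Sigma_p=\mathbf I_p$, $p\ge n$ and $p/n\to c\in[1,\infty)$. Put $N=n^2$ and $\hat\mu_n=(2n)^{-1}\sum_i(\delta_{\sqrt{\lambda_i}}+\delta_{-\sqrt{\lambda_i}})$, where the $\lambda_i$ are the eigenvalues of $\underline{\mathbf S}_n$. The case $p<n$ reduces to this one by transposition and rescaling.
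- **Model (W).** Here $\hat\mu_n$ is the ESD of the symmetric $n\times n$ matrix with zero diagonal and entries $X_{ij}/\sqrt n$ for $i<j$. Put $N=n^2/2$ and $c=1$. A diagonal of size $O(n^{-1/2})$ would not affect the results.

**In model (S), test functions $f$ are always even and measures are symmetric.** Thus $f(x)=g(x^2)$ represents the LSS $n^{-1}\sum_ig(\lambda_i)$.

In both models $\hat\mu_n$ converges to a law $\sigma_c$ with bounded density and second moment $c$. It is the symmetrized Marchenko–Pastur law or the semicircle law. Let $\mathcal P$ be the set of centred probability measures with finite positive variance. For $\mu\in\mathcal P$, put
$$s(\mu)=\frac1c\int x^2d\mu,\qquad \chi(\mu)=\iint\log|x-y|\,d\mu\,d\mu+(c-1)\int\log|x|\,d\mu .$$
Let $P$ be the law of $X_{11}$ and let $\mathrm{KL}$ denote relative entropy. Define
$$J(s)=\inf\{\mathrm{KL}(Q|P):\operatorname{Var}Q=s\},$$
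$$I(\mu)=\Big\{\chi(\sigma_c)-\chi(\mu)+\frac c2\log s(\mu)\Big\}+cJ(s(\mu)).\tag{2.1}$$
The expression in braces is invariant under dilations and does not depend on $P$.

For $\kappa\ge-2$, let $\mathbf G_\kappa$ be the symmetric matrix with independent centred Gaussian entries of variance $1/n$ off the diagonal and $(2+\kappa)/n$ on it. We use two known results.

**(G1)** (Ben Arous and Guionnet, 1997.) $F^{\mathbf G_0}$ satisfies the LDP with speed $n^2$ and good rate function
$$\mathcal I_0(\mu)=\frac14\int x^2d\mu-\frac12\iint\log|x-y|\,d\mu\,d\mu-\frac38 .$$

**(G2)** (Guionnet and Zeitouni, 2002, with the addendum.) Let $\mathbf D_n$ be deterministic real diagonal matrices of bounded norm with $F^{\mathbf D_n}\to\rho$. Then $F^{\mathbf G_0+\mathbf D_n}$ satisfies the LDP with speed $n^2$ and a good rate function $\mathcal I(\cdot\,|\rho)$ that depends only on $\rho$.

For $-2\le\kappa\le0$, define
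$$\mathcal I_\kappa(\mu)=\mathcal I_0(\mu^\circ)+\frac{(\int x\,d\mu)^2}{2(2+\kappa)}.\tag{2.2}$$
Here $\mu^\circ$ is $\mu$ translated to have mean zero, $0/0=0$, and the value is $\infty$ if $\int x^2d\mu=\infty$. For $\kappa>0$, let $\mathcal I_\kappa$ be the lower semicontinuous envelope of
$$\mu\mapsto\inf\Big\{\mathcal I(\mu|\rho)+\frac1{2\kappa}\int x^2d\rho:\ \rho\text{ compactly supported}\Big\}.\tag{2.3}$$

## 3. Main Results

For $f\in C_c^\infty(\mathbb R)$, put $\|f\|_*=\sum_{k=1}^8\|f^{(k)}\|_{L^1}$.

**Theorem 3.1.** *Consider model (S) or (W), and suppose that*

(A) *$P$ is supported in $[-K,K]$ and has mean zero and variance one.*

*There is $\varepsilon_0=\varepsilon_0(K,c)>0$ such that, for every $f\in C_c^\infty(\mathbb R)$ with $\|f\|_*<\varepsilon_0$,*
$$\lim_{n\to\infty}\frac1N\log\mathbb E\exp\Big(N\int f\,d\hat\mu_n\Big)=\Lambda(f):=\sup_{\mu\in\mathcal P}\Big\{\int f\,d\mu-I(\mu)\Big\}.\tag{3.1}$$
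*The supremum is attained at a unique $\mu_f$. For $\mu=\mu_f$,*
$$\lim_{\delta\downarrow0}\limsup_{n\to\infty}\Big|\frac1N\log\mathbb P\big(d(\hat\mu_n,\mu)<\delta\big)+I(\mu)\Big|=0.\tag{3.2}$$

The next corollary has no smallness condition on $f$. Lower tails follow by changing the sign of $f$.

**Corollary 3.1.** *Assume (A). Suppose that $f\in C_c^\infty(\mathbb R)$ does not coincide on $\operatorname{supp}\sigma_c$ with a polynomial of degree at most two. There is $x_0>0$ such that, whenever $0<a-\int f\,d\sigma_c<x_0$,*
$$\lim_{n\to\infty}\frac1N\log\mathbb P\Big(\int f\,d\hat\mu_n\ge a\Big)=-\min\Big\{I(\mu):\mu\in\mathcal P,\ \int f\,d\mu\ge a\Big\}.$$

**Corollary 3.2.** *Assume (A). Let $T=\mathrm{id}+u$ with $u\in C_c^\infty(\mathbb R)$, where $u$ is odd in model (S). Suppose that the image $\mu$ of $\sigma_c$ under $T$ is centred and has $s(\mu)=1$. If $\|u\|_{C^{10}}$ is sufficiently small in terms of $K$ and $c$, then (3.2) holds with $I(\mu)=\chi(\sigma_c)-\chi(\mu)$, whatever the law $P$.*

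**Remark 3.1.** For such $\mu$, the proportion of symmetric sign matrices with spectrum near $\mu$ has exponential order $e^{-n^2\mathcal I_0(\mu)}$. Thus Voiculescu's free entropy counts sign matrices.

**Remark 3.2.** Formula (3.2) cannot hold for all $\mu$. For sign matrices with $p=n=2^k$, Hadamard matrices give $\hat\mu_n=(\delta_1+\delta_{-1})/2$ with probability at least $2^{-n^2}$. Yet $I$ is infinite at this measure.

### 3.1. Case of $p/n\to\infty$

**Theorem 3.2.** *Suppose that (A) holds and that*

(B) *the matrices $\boldsymbol\Sigma_p$ are non-negative definite and bounded in norm, $p^{-1}\operatorname{tr}\boldsymbol\Sigma_p^2\to\theta>0$, and $p^{-1}\sum_a(\boldsymbol\Sigma_p)_{aa}^2\to\omega$;*

(C) *$n\to\infty$ and $p/n\to\infty$.*

*Then $F^{\mathbf A_n}$ satisfies the LDP in the weak topology with speed $n^2$ and good rate function $\mathcal I_\kappa$, where $\kappa=(\nu_4-3)\omega/\theta$.*

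**Remark 3.3.** The number $\kappa$ is the parameter in the CLT of Qiu, Li and Yao (2021). In this regime it also determines all deviations at speed $n^2$. By contrast, (2.1) involves the function $J$.

## 4. Applications to Hypothesis Testing

We consider two statistics for $H_0:\boldsymbol\Sigma_p=\mathbf I_p$ studied by Qiu, Li and Yao (2021). We truncate both, so that a few outlying eigenvalues cannot dominate.

### 4.1. The quasi-likelihood ratio statistic

Let $p/n\to c\in(1,\infty)$. Choose $g\in C_c^\infty(0,\infty)$ equal to $x-\log x-1$ on a neighbourhood of $[(1-c^{-1/2})^2,(1+c^{-1/2})^2]$. Put
$$\mathcal L_n=\frac1n\operatorname{tr}g(\mathbf X^\top\mathbf X/p),\qquad F_1(y)=1+(y-1)\log(1-1/y).$$

**Proposition 4.1.** *Under (A) and $H_0$, for all $c'<c$ sufficiently close to $c$,*
$$\lim_{n\to\infty}\frac1{n^2}\log\mathbb P\big(\mathcal L_n\ge F_1(c')\big)=-\frac12\int_{c'}^c\{F_1(c')-F_1(y)\}\,dy.$$

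In this range, the exponent of the p-value is the same for every bounded data distribution.

### 4.2. The Ledoit–Wolf statistic

When $p/n\to\infty$, the leading random part of the Ledoit–Wolf statistic is the variance of $F^{\mathbf A_n}$. Let $V_L$ be the empirical variance of the eigenvalues of $\mathbf A_n$ after they are clipped to $[-L,L]$.

**Proposition 4.2.** *Under (A), (C) and $H_0$, for $1<v<L^2/9$,*
$$\lim_{n\to\infty}\frac1{n^2}\log\mathbb P(V_L\ge v)=-\min_{1\le w\le v}\Big\{\frac{w-1-\log w}4+\frac{v-w}{2(\nu_4-1)}\Big\}.$$

The minimum takes its Gaussian value $(v-1-\log v)/4$ if $\nu_4\le3$ or $v\le1+2/(\nu_4-3)$. Beyond this threshold it is linear in $v$, and a Gaussian calibration understates the p-value by an exponential factor.

## 5. Proof of Theorem 3.1

### 5.1. Linearization and rational test functions

In model (W), let $\mathbf W$ be the Wigner matrix. In model (S), put
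$$\mathbf W=\frac1{\sqrt n}\begin{pmatrix}0&\mathbf X\\\mathbf X^\top&0\end{pmatrix}.$$
The variables $x_e=\sqrt n\,W_{ij}$ are indexed by the edges $e=\{i,j\}\in\mathcal E$ of a complete or complete bipartite graph. Up to an additive constant, $N\int f\,d\hat\mu_n$ equals $H(x)=\frac n2\operatorname{tr}f(\mathbf W)$. Let $\mathbb P_f$ be the probability measure proportional to $e^HP^{\otimes\mathcal E}$. It is invariant under permutations within each vertex class.

Call $f$ *rational* if
$$f(x)=\text{const}+\sum_{z\in Z}c_z\log(x-z),\qquad c_{\bar z}=\bar c_z,$$
where $Z\subset\{0<|\Im z|\le1\}$ is finite and closed under conjugation. Put $[f]=\sum_z|c_z||\Im z|^{-6}$, so that $\|f''\|_\infty\le[f]$.

For $f\in C_c^\infty$, apply the Helffer–Sjöstrand formula to $f'$ with an almost analytic extension of order six. It gives $f'(x)=\int(x-z)^{-1}\rho(dz)$, where $\rho$ is compactly supported in $\{|\Im z|\le1\}$ and $\int|\Im z|^{-6}d|\rho|\le C\|f\|_*$. Discard a thin strip around $\mathbb R$, discretize, and symmetrize under conjugation and, in model (S), parity. This produces rational $f_k$ with
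$$[f_k]\le C\|f\|_*,\qquad f_k(0)=f(0),\qquad\|f_k'-f'\|_\infty\to0.\tag{5.1}$$

### 5.2. Strategy of the proof

Given $f$ and $\mu\in\mathcal P$, put
$$s=s(\mu),\qquad\beta=\frac1{cs}\int xf'\,d\mu,\qquad V(x)=\Big(\beta+\frac1s\Big)\frac{x^2}2-f(x)+x\int f'd\mu.$$
We call $\mu$ *stationary* for $f$ if the following two conditions hold.

(a) For some $m$, the law $Q(dt)\propto e^{\beta(t-m)^2/2}P(dt)$ has mean $m$ and variance $s$.

(b) For every $\phi\in C^1(\mathbb R)$ with bounded derivative,
$$\iint\phi[x,y]\,d\mu\,d\mu+(c-1)\int\phi[x,0]\,d\mu=\int V'\phi\,d\mu.\tag{5.2}$$

The next two propositions hold for some $\varepsilon_1,a_0>0$ depending only on $K$ and $c$.

**Proposition 5.1.** *If $f$ is rational and $[f]\le\varepsilon_1$, every weak limit point of $\mathbb E_f\hat\mu_n$ is stationary for $f$.*

**Proposition 5.2.** *Let $f\in C^2$ with $\|f''\|_\infty\le\varepsilon_1$, and let $\mu$ be stationary for $f$. Then $I(\mu)<\infty$ and, for all $\mu'\in\mathcal P$,*
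$$\int f\,d\mu'-I(\mu')\le\int f\,d\mu-I(\mu)-a_0W_2(\mu,\mu')^2.\tag{5.3}$$

We first deduce the theorem. Note that $\int x^2d\hat\mu_n\le C$ always, and that $s(\mu)\le K^2$ whenever $I(\mu)<\infty$.

Let $f$ be rational with $[f]\le\varepsilon_1$. By tightness and the two propositions, $\mathbb E_f\hat\mu_n$ converges to the unique maximizer $\mu_f$. The case $f=0$ shows that $\sigma_c$ is stationary for $0$, that $I\ge0$, and that $\Lambda(0)=0$. By uniform integrability and dominated convergence,
$$\frac1N\log\mathbb Ee^{N\int f d\hat\mu_n}=\int_0^1\mathbb E_{uf}\!\int f\,d\hat\mu_n\,du\longrightarrow\int_0^1\!\int f\,d\mu_{uf}\,du=\Lambda(f).$$
The last equality holds because $\int f\,d\mu_{uf}$ is a subgradient of the convex function $u\mapsto\Lambda(uf)$.

Now let $f\in C_c^\infty$ have small norm, and take $f_k$ from (5.1). Replacing $f$ by $f_k$ changes both sides of (3.1) by at most $C\|f_k'-f'\|_\infty$, uniformly in $n$. This proves (3.1). By (5.3), the measures $\mu_{f_k}$ form a $W_2$-Cauchy sequence. They satisfy $s\ge1/2$, as shown in Section 5.6. Since $I$ is $W_2$-lower semicontinuous on $\mathcal P$, their limit $\mu_f$ is a maximizer and satisfies (5.3). It is therefore unique.

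For any test function $g\in C_c^\infty$, (5.3) gives
$$\Lambda(f+ug)=\Lambda(f)+u\int g\,d\mu_f+O(u^2).\tag{5.4}$$
By (3.1) and Chernoff's bound, $\hat\mu_n\to\mu_f$ in $\mathbb P_f$-probability. On the event $\{d(\hat\mu_n,\mu_f)<\delta\}$, the quantity $N^{-1}\log(d\mathbb P_f/d\mathbb P)$ equals $I(\mu_f)+O(\delta)+o(1)$. This proves (3.2).

### 5.3. Concentration under the tilted law

In Sections 5.3–5.5, $f$ is rational and $\mathbb E=\mathbb E_f$. Constants may depend on $f$ and $Z$. We may add points to $Z$ with coefficient zero.

Let $\operatorname{Var}_e$ be the conditional variance given all coordinates but $x_e$. Let $\operatorname{osc}_eF$ be the oscillation of $F$ as $x_e$ ranges over $[-K,K]$, and put $\Gamma(F)=\sum_e(\operatorname{osc}_eF)^2$. By Lemmas A.1 and A.2, if $\varepsilon_1(K,c)$ is small and $n$ is large, then
$$\operatorname{Var}F\le2\sum_e\mathbb E\operatorname{Var}_eF\le2\,\mathbb E\,\Gamma(F).\tag{5.5}$$
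Taylor's formula gives
$$\Gamma(F)\le C|\nabla F|^2+C\sum_e\sup_{x_e}|\partial_e^2F|^2.\tag{5.6}$$
Put $\mathbf G(z)=(\mathbf W-z)^{-1}$ and $S_{ij}(z)=\sqrt n\,G_{ij}(z)$. For an edge $e$, let $Y_e=(x_e,(S_e(z))_{z\in Z})$.

**Lemma 5.1.**

1. *$\operatorname{Var}G_{ii}=O(1/n)$. For $i\ne j$, $\mathbb ES_{ij}=O(n^{-1/2})$ and $\mathbb E|S_{ij}|^4\le C$.*
2. *For disjoint edges $e,e'$ and real $\varphi\in C_c^2$, $\operatorname{Cov}(\varphi(Y_e),\varphi(Y_{e'}))\to0$.*
3. *$\widetilde{\mathbf W}=\mathbf W-\mathbb E\mathbf W$ satisfies $\mathbb E\operatorname{tr}\widetilde{\mathbf W}^4\le Cn$.*

*Proof.* (1) For $e=\{k,l\}$ we have $\partial_eS_{ij}=-G_{ik}G_{lj}-G_{il}G_{kj}$. The resolvent identity gives
$$\sup_{x_e}|\partial_e^2S_{ij}|\le Cn^{-1/2}(|G_{ik}|+|G_{il}|).$$
Since $\|\mathbf G\|\le C$, we get $\Gamma(S_{ij})\le C$ and $\Gamma(|S_{ij}|^2)\le C(1+|S_{ij}|^2)$. The sum of the entries of $\mathbf G$ over any product of two vertex classes is $O(n)$. Permutation invariance therefore gives $\mathbb EG_{ij}=O(1/n)$ for $i\neq j$. Now apply (5.5) to $S_{ij}$ and to $|S_{ij}|^2$.

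(2) The map $x\mapsto(Y_e)_{e\in\mathcal E}$ is $C$-Lipschitz for the Euclidean norms. Its second derivative in any one coordinate has norm $O(n^{-1/2})$. Hence $F=|\mathcal E|^{-1}\sum_e\varphi(Y_e)$ satisfies $|\nabla F|\le C/n$ and $|\partial_e^2F|\le Cn^{-3/2}$, so $\operatorname{Var}F=O(1/n)$. All but a fraction $O(1/n)$ of the pairs of edges are disjoint, and all disjoint pairs have the same covariance.

(3) By (5.5), the sum of the variables on the edges at one vertex has variance $O(n)$. By symmetry, two of them have covariance $O(1/n)$. Thus $\mathbb E(\widetilde{\mathbf W}^2)_{ij}=O(1/n)$ for $i\ne j$. Also $\Gamma((\widetilde{\mathbf W}^2)_{ij})\le C/n$, and the diagonal entries of $\widetilde{\mathbf W}^2$ are bounded. Summing $\mathbb E(\widetilde{\mathbf W}^2)_{ij}^2$ proves the claim. ∎

### 5.4. The limiting law at one edge

Pass to a subsequence along which $\mathbb E\hat\mu_n\to\mu$ and $Y_e$ converges in law. Put $g(z)=\int(x-z)^{-1}d\mu$. By symmetry and Lemma 5.1, $G_{ii}(z)$ converges in $L^2$ to a constant $g_i(z)$. We have $g_i=g$, except that $g_i=(g-(c-1)/z)/c$ on the class of $p$ vertices in model (S). For every edge $\{i,j\}$, therefore,
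$$g_i(z)g_j(z)=\gamma_z:=\frac{g(z)}c\Big(g(z)-\frac{c-1}z\Big).$$

**Lemma 5.2.** *There is a possibly degenerate Gaussian law $\mathcal N$ on vectors $b=(b_z)_{z\in Z}$ with $b_{\bar z}=\bar b_z$ for which the following holds. The limit law of $Y_e$ is that of $(t,(S_z)_z)$, where $S_z=\gamma_z(b_z-t)$ and $(t,b)$ has law proportional to*
$$e^{q(t,b)}P(dt)\mathcal N(db),\qquad q(t,b)=-\frac12\sum_zc_z\gamma_z(t-b_z)^2.\tag{5.7}$$

*Proof.* **Step 1: removing four vertices.** Label four vertices $1,\dots,4$ so that $\{1,2\}$ and $\{3,4\}$ are edges, $1$ and $3$ are in the same class, and $2$ and $4$ are in the same class. Let $\mathbf R$ be $\mathbf W$ with these vertices deleted, and put $\mathbf G^\circ=(\mathbf R-z)^{-1}$. Let $\mathbf y_i$ be the $i$-th column of $\sqrt n\,\mathbf W$, restricted to the remaining vertices, and put $t_{ij}=\sqrt n\,W_{ij}$.

By the Schur complement formula, the inverse of $(G_{ij})_{i,j\le4}$ is $\mathbf D+n^{-1/2}\mathbf U$. Here $\mathbf D$ is diagonal, $\mathbf U$ has zero diagonal, and
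$$D_i=-z-\frac{\mathbf y_i^\top\mathbf G^\circ\mathbf y_i}n,\qquad U_{ij}=t_{ij}-b_{ij},\qquad b_{ij}=\frac{\mathbf y_i^\top\mathbf G^\circ\mathbf y_j}{\sqrt n}.$$
This inverse and the numbers $1/G_{ii}$ are bounded, because the columns of $\mathbf W$ have bounded norm. Comparing $(G_{ij})_{i,j\le4}$ with its diagonal gives $\|\mathbf U\|\le C\max_{i\ne j\le4}|S_{ij}|$. Write $|\mathbf U|=\max_z\|\mathbf U(z)\|$. Then $\mathbb E|\mathbf U|^2\le C$.

Let $\mathbf W_i$ be $\mathbf R$ with only the vertex $i$ restored. For fixed $\mathbf R$ and $0\le\theta\le1$, let $\mathbb P^\theta$ be the tilted law of the remaining variables with Hamiltonian
$$\theta H+(1-\theta)\sum_{i=1}^4\frac n2\operatorname{tr}f(\mathbf W_i).$$
Thus $\mathbb P^1=\mathbb P_f(\cdot\,|\mathbf R)$. Under $\mathbb P^0$, the vectors $\mathbf y_i$ and the edge variables $t_{ij}$ are independent, and the latter have law $P$.

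The hypotheses of Lemma A.1 are preserved by freezing coordinates, by sums over disjoint sets of variables, and by convex combinations. Hence every $\mathbb P^\theta$ satisfies (5.5). By the Schur determinant formula, $d\mathbb P^\theta/d\mathbb P^0\propto e^{\theta\mathcal Q}$, where
$$\mathcal Q=\frac n2\sum_zc_z\{\operatorname{tr}\log(\mathbf D+n^{-1/2}\mathbf U)-\operatorname{tr}\log\mathbf D\}.$$
The logarithms are principal. Indeed, all the matrices involved have their spectra in the half-plane containing $-z$, and the branches agree as $|\Im z|\to\infty$.

**Step 2: tightness under $\mathbb P^0$.** We have $\Gamma(U_{ij})\le C$ and $\Gamma(D_i)\le C/n$. Moreover, $\operatorname{tr}(\mathbf D^{-1}\partial_e\mathbf U)=0$ and
$$\|(\mathbf D+n^{-1/2}\mathbf U)^{-1}-\mathbf D^{-1}\|\le Cn^{-1/2}|\mathbf U|.$$
It follows that $|\partial_e\mathcal Q|\le C|\mathbf U|\sum_z(\sqrt n\|\partial_e\mathbf D\|+\|\partial_e\mathbf U\|)$. If $x_e$ is the $k$-th coordinate of some $\mathbf y_i$, this gives
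$$\operatorname{osc}_e\mathcal Q\le Cn^{-1/2}(1+|\mathbf U|)\Big(1+\sum_{z,j}|(\mathbf G^\circ\mathbf y_j)_k|\Big).$$
For the at most six other edges, $\operatorname{osc}_e\mathcal Q\le C(1+|\mathbf U|)$. Therefore $\Gamma(\mathcal Q)\le C(1+|\mathbf U|^2)$, and
$$\Big|\frac d{d\theta}\mathbb E^\theta\mathbf U\Big|=|\operatorname{Cov}^\theta(\mathbf U,\mathcal Q)|\le C(1+|\mathbb E^\theta\mathbf U|).$$
Gronwall's inequality yields
$$|\mathbb E^0\mathbf U|\le C(1+|\mathbb E^1\mathbf U|).\tag{5.8}$$

**Step 3: conditional limits.** Call a deterministic sequence $\mathbf R_n$ *regular* if $\mathbb E^1|\mathbf U|^2$ stays bounded and $\mathbb E^1|G_{ii}(z)-g_i(z)|\to0$ for $i\le4$ and $z\in Z$. Fix such a sequence and put $\bar{\mathbf y}_i=\mathbb E^0\mathbf y_i$. Since $\bar{\mathbf y}_1=\bar{\mathbf y}_3$,
$$|\Im\,\mathbb E^0U_{13}|=n^{-1/2}|\Im z|\,|\mathbf G^\circ\bar{\mathbf y}_1|^2.$$
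The same identity holds for the pair $2,4$. By (5.8), $|\mathbf G^\circ\bar{\mathbf y}_i|^2=O(\sqrt n)$ for all $i\le4$. Under $\mathbb P^0$, consequently,
$$b_{ij}=\mathbb E^0b_{ij}+n^{-1/2}(\mathbf y_i-\bar{\mathbf y}_i)^\top\mathbf G^\circ(\mathbf y_j-\bar{\mathbf y}_j)+o_{L^2}(1),$$
and the means are bounded.

Apply Lemma A.3 to the real and imaginary parts of the matrices $\mathbf G^\circ(z)$. Along a subsequence, the six vectors $(b_{ij}(z))_z$ converge under $\mathbb P^0$ to independent Gaussian vectors, independent of the $t_{ij}$. Also, $D_i$ converges to a non-zero constant $d_i$.

Uniformly for bounded $\mathbf U$, Taylor expansion gives
$$\mathcal Q=-\frac12\sum_{i<j}\sum_z\frac{c_zU_{ij}^2}{D_iD_j}+o(1),\qquad S_{ij}=-\frac{U_{ij}}{D_iD_j}+o(1),\qquad G_{ii}=\frac1{D_i}+o(1).$$
The variables $(t,b,\mathbf D)$ are tight under $\mathbb P^1$ as well, so we may assume that they converge in law. For continuous compactly supported $\varphi$, we have $\mathbb E^1\varphi=\mathbb E^0[\varphi e^{\mathcal Q}]/\mathbb E^0e^{\mathcal Q}$. Taking $\varphi\ge0$ with positive integral under both limit laws shows that $\mathbb E^0e^{\mathcal Q}$ has a finite positive limit.

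Hence the limit under $\mathbb P^1$ is the limit under $\mathbb P^0$, tilted by the exponential of the displayed quadratic form. In particular $1/d_i=g_i$. The quadratic form is a sum over pairs. Thus $Y_{12}$ and $Y_{34}$ are independent in the limit, and each has a law of the form (5.7).

**Step 4: removing the conditioning.** By Markov's inequality, for every $\delta>0$ there are sets of values of $\mathbf R$, of probability at least $1-\delta$, from which every selected sequence is regular. Given $\mathbf R$, the variables $Y_{12}$ and $Y_{34}$ have the same law. Step 3 therefore shows that, for real $\varphi\in C_c^2$,
$$\mathbb E[\varphi(Y_{12})\varphi(Y_{34})\,|\,\mathbf R]-\mathbb E[\varphi(Y_{12})\,|\,\mathbf R]^2\to0\quad\text{in probability}.$$
With Lemma 5.1(2), this gives $\operatorname{Var}\mathbb E[\varphi(Y_{12})|\mathbf R]\to0$. Using a countable convergence-determining family of $\varphi$, choose a regular sequence along which the conditional law of $Y_{12}$ tends to its unconditional limit. Step 3 identifies this limit. ∎

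### 5.5. Proof of Proposition 5.1

The function $q$ in (5.7) is a real quadratic polynomial. Since $\int e^qd\mathcal N$ is finite for some $t$, it is finite for every real $t$, and its logarithm $\psi(t)$ is a polynomial of degree at most two. Let $\mathbb E_t$ denote expectation under the normalized law $e^{q(t,b)}\mathcal N(db)$. This law is Gaussian, and its mean is affine in $t$.

Let $Q\propto e^\psi P$ be the law of $t$, with mean $m$ and variance $s>0$. Put $h=\partial_tq=\sum_zc_zS_z$. Then $\psi'(t)=\mathbb E_th$. By Lemma 5.1(1), $S_z$ and $h$ have mean zero, so there are constants $\alpha_z$ and $\beta$ with
$$\mathbb E_tS_z=\alpha_z(t-m),\qquad\mathbb E_th=\beta(t-m).$$
Thus $Q\propto e^{\beta(t-m)^2/2}P$ and $\mathbb E[th]=\beta s$. Differentiating $\mathbb E_tS_z$ gives $\alpha_z=\operatorname{Cov}_t(h,S_z)-\gamma_z$. Hence $\mathbb E[tS_z]=\alpha_zs$ and $\mathbb E[hS_z]=\alpha_z+\gamma_z+\beta\alpha_zs$, which yields
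$$\mathbb E[hS_z]-\gamma_z=(\beta+1/s)\,\mathbb E[tS_z].\tag{5.9}$$

By the fourth moment bound, these expectations are limits of their finite-$n$ versions. There $h$ is replaced by $\sqrt n\,f'(\mathbf W)_{ij}$. Put $\phi(x)=(x-z)^{-1}$ and average over the edges to get
$$c\,\mathbb E[tS_z]=\int x\phi\,d\mu,\qquad c\,\mathbb E[th]=\int xf'\,d\mu,$$
$$c\,\mathbb E[hS_z]=\int f'\phi\,d\mu-\int f'd\mu\int\phi\,d\mu.$$
In model (W), the subtracted product comes from the diagonal terms of $\operatorname{tr}f'(\mathbf W)\mathbf G$. In model (S), it vanishes and $f'(\mathbf W)$ is supported on the edges, because $f'$ is odd.

The matrix $\mathbb E\mathbf W$ is the sum of a matrix of rank at most two and a matrix of norm $O(n^{-1/2})$. So $\widetilde{\mathbf W}$ has the same limiting spectrum as $\mathbf W$. We have $\operatorname{tr}\widetilde{\mathbf W}=0$ and $\mathbb E\operatorname{tr}\widetilde{\mathbf W}^2=2|\mathcal E|\operatorname{Var}(x_e)/n$. Lemma 5.1(3) allows passage to the limit in the first two moments. Thus $\mu$ is centred and $s(\mu)=s$.

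It follows that $s$ and $\beta$ agree with the quantities of Section 5.2, and that (a) holds. In particular, they do not depend on $Z$.

For $\phi(x)=(x-z)^{-1}$, the left side of (5.2) is $-g^2+(c-1)g/z=-c\gamma_z$. So (5.9) is exactly (5.2). Any $z$ with $0<|\Im z|\le1$ can be added to $Z$, and linear combinations of these resolvents approximate $C_c^1$ functions in the $C^1$ norm. A cutoff and dominated convergence then give (b). ∎

### 5.6. Proof of Proposition 5.2

Put $\varepsilon=\|f''\|_\infty$. Since $\mu$ is centred, $|\int xf'd\mu|\le\varepsilon cs$, so $|\beta|\le\varepsilon$. For small $\varepsilon_1$, condition (a) gives $1/2\le s\le2$, and hence $V''\ge1/4$.

If $Q'\ll P$ has mean $m'$ and variance $s'$, then
$$\mathrm{KL}(Q'|P)-\mathrm{KL}(Q|P)=\mathrm{KL}(Q'|Q)+\frac\beta2\{s'-s+(m'-m)^2\}.$$
Pinsker's inequality gives $\mathrm{KL}(Q'|Q)\ge a_1\{(s'-s)^2+(m'-m)^2\}$ for some $a_1=a_1(K)>0$. For small $\varepsilon_1$ we conclude that $J(s)=\mathrm{KL}(Q|P)$ and
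$$J(s')\ge J(s)+\frac\beta2(s'-s)+a_1(s'-s)^2.\tag{5.10}$$

Taking $\phi(x)=\arctan(k(x-x_0))$ in (5.2) and letting $k\to\infty$ shows that $\mu$ has no atoms. Let $I(\mu')<\infty$ and write $s(\mu')=r^2s$ with $r>0$. There is a non-decreasing map $T$, odd in model (S), such that $rT$ transports $\mu$ to $\mu'$. Under $\mu$, the functions $T(x)$ and $x$ have the same first two moments. Put $w=\|T-\mathrm{id}\|_{L^2(\mu)}$.

By clipping and mollifying, approximate $T$ by smooth bounded non-decreasing functions, $\mu$-almost everywhere and in $L^2(\mu)$. Equation (5.2) and Fatou's lemma give
$$\iint T[x,y]\,d\mu\,d\mu+(c-1)\int\frac{T(x)}x\,d\mu\le\int V'T\,d\mu.$$
Subtract (5.2) with $\phi(x)=x$. Using $\log u\le u-1$ and then $V''\ge1/4$, we obtain
$$\chi(\mu\circ T^{-1})\le\chi(\mu)+\int V'(x)(T-x)\,d\mu\le\chi(\mu)+\int\{f-f(T)\}\,d\mu-\frac{w^2}8.$$
The choice $\mu'=\sigma_c$ shows that $\chi(\mu)>-\infty$, so $I(\mu)<\infty$.

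By dilation invariance in (2.1) and by (5.10), the difference $\{\int f\,d\mu'-I(\mu')\}-\{\int f\,d\mu-I(\mu)\}$ is at most
$$\int\{f(rT)-f(T)\}\,d\mu-\frac{c\beta s}2(r^2-1)-ca_1s^2(r^2-1)^2-\frac{w^2}8.$$
Since $T$ is centred and $\int xf'd\mu=c\beta s$, the integral equals
$$c\beta s(r-1)+O\big(\varepsilon|r-1|(w+|r-1|)\big).$$
The terms linear in $r-1$ cancel. For small $\varepsilon_1$, what remains is at most a negative constant times $w^2+(r-1)^2$. Finally, $W_2(\mu,\mu')\le w+|r-1|\sqrt{cs}$. ∎

## 6. Proof of Theorem 3.2

### 6.1. Strategy of the proof

Let $\Phi(\mathbf M)/n^2$ be a smooth function of the real and imaginary parts of finitely many values $n^{-1}\operatorname{tr}(\mathbf M-z_l)^{-1}$, with $z_l\notin\mathbb R$. We show that
$$\log\mathbb Ee^{\Phi(\mathbf A_n)}-\log\mathbb Ee^{\Phi(\mathbf G_\kappa)}=o(n^2).\tag{6.1}$$
Both ESDs are exponentially tight, by Lemmas A.4 and A.5. By the Stone–Weierstrass theorem, functions $\Phi/n^2$ of this form approximate any bounded continuous function of the ESD uniformly on compact sets, and they can be chosen with a common bound. So (6.1) extends to all bounded continuous functions. Lemma A.5 and Bryc's theorem then prove the theorem.

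Write $\boldsymbol\Sigma=\boldsymbol\Sigma_p$ and $\tau^2=n\operatorname{tr}\boldsymbol\Sigma^2\asymp np$. Take $\mathbf G_\kappa$ independent of $\mathbf X$. For $0<t<1$, put
$$\Psi(\mathbf M)=\Phi(\sqrt t\,\mathbf M+\sqrt{1-t}\,\mathbf G_\kappa).$$
Let $\langle\cdot\rangle$ denote expectation under the law tilted by $e^{\Psi(\mathbf A_n)}$. Differentiating the resolvents gives $D\Psi[\mathbf B]=n\operatorname{tr}\boldsymbol\Theta\mathbf B$ with $\boldsymbol\Theta$ symmetric, and
$$\|\boldsymbol\Theta\|\le C\sqrt t,\qquad|D^k\Psi[\mathbf B_1,\dots,\mathbf B_k]|\le C\sqrt t\,n\prod_i\|\mathbf B_i\|_F\quad(k=2,3).\tag{6.2}$$
Let $\mathbb E'$ integrate an independent copy $\mathbf G'$ of $\mathbf G_\kappa$. Gaussian integration by parts gives
$$\frac d{dt}\log\mathbb Ee^{\Psi(\mathbf A_n)}=\frac1{2t}\Big\langle D\Psi[\mathbf A_n]-\mathbb E'\{D\Psi[\mathbf G']^2+D^2\Psi[\mathbf G',\mathbf G']\}\Big\rangle,\tag{6.3}$$
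with derivatives evaluated at $\mathbf A_n$. Call a term *negligible* if it is $\sqrt t\,o(n^2)$ uniformly in $t$. It suffices to show that the bracket in (6.3) is negligible.

### 6.2. Expansion in one entry

For $e=(a,j)$, write $x_e=X_{aj}$ and $\mathbf v_a=\mathbf X^\top\boldsymbol\Sigma\mathbf e_a$, and put $\ell_a=(1+|\mathbf v_a|^2)/p$. Then
$$\mathbf B_e:=\partial_e\mathbf A_n=(\mathbf v_a\mathbf e_j^\top+\mathbf e_j\mathbf v_a^\top)/\tau .$$
The first two derivatives of $\Psi(\mathbf A_n)$ in $x_e$ are $h_e$ and $k_e=k_e^0+k_e^1$, where
$$h_e=\frac{2n}\tau(\boldsymbol\Sigma\mathbf X\boldsymbol\Theta)_{aj},\qquad k_e^0=\frac{2n}\tau\Sigma_{aa}\Theta_{jj},\qquad k_e^1=D^2\Psi[\mathbf B_e,\mathbf B_e].$$
We always have $|k_e^1|\le C\sqrt t\,\ell_a$, $\sum_e\ell_a\le Cn^2$ and $\sum_e\{h_e^2+(k_e^0)^2\}\le Ctn^2$. Moreover,
$$2D\Psi[\mathbf A_n]=\sum_e(x_eh_e-k_e^0).\tag{6.4}$$

Put $\varrho(u)=u^2\min(|u|,1)$ and $\mathbf d=(\Sigma_{aa})_a$. Consider the four quantities
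$$\frac1t\sum_e\varrho(h_e),\quad\sum_e\ell_a\min(\ell_a,1),\quad\frac np\|\mathbf X^\top\boldsymbol\Sigma^2\mathbf X-(\operatorname{tr}\boldsymbol\Sigma^2)\mathbf I\|_{\rm tr},\quad\frac{n^{3/2}}p|\mathbf X^\top\boldsymbol\Sigma\mathbf d|.\tag{6.5}$$
Each is at most $Cn^2$. By Lemma A.4 and $n/p\to0$, each is at most $\delta n^2$ outside an event of probability $e^{-a_\delta np}$. The tilted density is at most $e^{Cn^2}$. Hence all four have tilted expectation $o(n^2)$, uniformly in $t$.

We need an expansion in one variable. Let $\psi\in C^3[-K,K]$ with $r=\sup|\psi'''|\le1$, and put $h=\psi'(x)$ and $k=\psi''(x)$. Under the law proportional to $e^\psi P$,
$$\Big|\mathbb E\Big\{xh-k-h^2-\frac32\nu_3hk-\frac{\nu_4-3}2k^2\Big\}\Big|\le C\,\mathbb E\{r+\varrho(h)+\varrho(k)\}.\tag{6.6}$$
To prove it, put $\alpha=\psi'(0)$, $\beta=\psi''(0)$ and $w=|\alpha|+|\beta|$. If $w\ge1$, the left side is $O(w^2)$. If $w\le1$, the density is $1+\alpha x+\beta(x^2-1)/2+O(w^2+r)$. Up to errors $O(w^3+r)$, we then have
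$$\mathbb E(xh-k)=\alpha^2+\tfrac32\nu_3\alpha\beta+\tfrac12(\nu_4-1)\beta^2,\quad\mathbb Eh^2=\alpha^2+\beta^2,\quad\mathbb Ehk=\alpha\beta,\quad\mathbb Ek^2=\beta^2.$$
Since $w\le C(|h|+|k|+r)$ at every point, (6.6) follows.

Call $e$ *good* if $|\mathbf v_a|^2\le p$ when $x_e$ is set to zero. This event does not depend on $x_e$. For good $e$ we have $\ell_a\le C$. By (6.2), the supremum $r_e$ of the absolute third derivative in $x_e$ then satisfies
$$r_e\le C\sqrt t\,\{(1+|\mathbf v_a|)/p+\ell_an^{-1/2}\}.$$
Thus $r_e\le1$ for large $n$, and the sum of the $r_e$ over good $e$ is $O(\sqrt t\,n^{3/2})$.

Apply (6.6) to each good $e$, conditionally on the other variables. The errors have negligible sum, by (6.5) and $|k_e^0|\le C\sqrt{tn/p}$. By (6.5) and the Cauchy–Schwarz inequality, we may also replace $k_e$ by $k_e^0$ in the quadratic terms.

If $e$ is not good, then $\ell_a\ge1/2$. In such a row $a$, the sum over $j$ of
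$$|h_e|+h_e^2+|k_e^0|+(k_e^0)^2+|k_e^1|$$
is at most $C\sqrt t\,n\ell_a$. These terms are therefore negligible by (6.5). From (6.4) we obtain, up to a negligible error,
$$2\langle D\Psi[\mathbf A_n]\rangle=\sum_e\Big\langle k_e^1+h_e^2+\frac32\nu_3h_ek_e^0+\frac{\nu_4-3}2(k_e^0)^2\Big\rangle.\tag{6.7}$$

### 6.3. Identification of the limit

The sum of the terms $h_ek_e^0$ is bounded in absolute value by $Ct$ times the last quantity in (6.5), so it is negligible. By the third quantity in (6.5), we may replace $\mathbf X^\top\boldsymbol\Sigma^2\mathbf X$ by $(\operatorname{tr}\boldsymbol\Sigma^2)\mathbf I$ in
$$\sum_eh_e^2=\frac{4n^2}{\tau^2}\operatorname{tr}(\boldsymbol\Theta^2\mathbf X^\top\boldsymbol\Sigma^2\mathbf X),\qquad\sum_ek_e^1=\frac1{\tau^2}\sum_j\operatorname{tr}(\mathbf C_j\mathbf X^\top\boldsymbol\Sigma^2\mathbf X).$$
Here $\mathbf C_j$ is the matrix of the quadratic form $\mathbf v\mapsto D^2\Psi[\mathbf B,\mathbf B]$ with $\mathbf B=\mathbf v\mathbf e_j^\top+\mathbf e_j\mathbf v^\top$, so $\|\mathbf C_j\|\le C\sqrt t\,n$.

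By (B), the terms in $h_e^2$ and $(k_e^0)^2$ in (6.7) then contribute, up to a negligible error,
$$4n\operatorname{tr}\boldsymbol\Theta^2+2n\kappa\sum_j\Theta_{jj}^2=2\,\mathbb E'D\Psi[\mathbf G']^2.$$
The terms $k_e^1$ contribute
$$\frac1n\sum_j\operatorname{tr}\mathbf C_j=2\,\mathbb E'D^2\Psi[\mathbf G',\mathbf G']+O(\sqrt t\,n).$$
Thus the bracket in (6.3) is negligible. Integrating over $t$ proves (6.1). ∎

## Appendix A. Some Technical Lemmas

Let $H$ be bounded and measurable on $[-K,K]^{\mathcal E}$, with $\mathcal E$ finite. For $e\ne e'$, define
$$\Delta_{ee'}(x;a,b)=H(x^{e\to a,\,e'\to b})-H(x^{e\to a})-H(x^{e'\to b})+H(x),$$
where the superscripts indicate replacement of coordinates. Put $\Delta_{ee}=0$ and $d_{ee'}(x)=\sup_{a,b}|\Delta_{ee'}(x;a,b)|$.

**Lemma A.1.** *There is an absolute constant $\delta_0>0$ with the following property. Suppose that, for all $x,a,b\in[-K,K]^{\mathcal E}$,*
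$$\big\|\big(\Delta_{ee'}(x;a_e,b_{e'})\big)_{e,e'}\big\|\le\delta_0,\qquad\max_e\sum_{e'}d_{ee'}(x)^2\le\delta_0^2.$$
*Then the law proportional to $e^HP^{\otimes\mathcal E}$ satisfies $\operatorname{Var}F\le2\sum_e\mathbb E\operatorname{Var}_eF$.*

*Proof.* Let $\mathbb E_e$ be the conditional expectation given all coordinates but $x_e$. Put $L=\sum_e(1-\mathbb E_e)$ and $\mathcal D=\mathbb E[FLF]=\sum_e\mathbb E\operatorname{Var}_eF$. Given $x$, draw each $s_e$ independently from the conditional law of the coordinate $e$. Put $u_e=F(x^{e\to s_e})-F(x)$. Then
$$\mathbb E|u|^2=2\mathcal D,\qquad\mathbb E(LF)^2=\mathcal D+\sum_{e\ne e'}\mathbb Eu_eu_{e'}.$$

Fix $e\ne e'$ and condition on the other coordinates. Let $k=k_{ee'}$ be the density of $(x_e,x_{e'})$ with respect to the product of its marginals. Relative to the corresponding product of four marginals, $(x_e,x_{e'},s_e,s_{e'})$ has density $k(x_e,x_{e'})k(s_e,x_{e'})k(x_e,s_{e'})$. After multiplication by $k(s_e,s_{e'})$, this is invariant under $x_e\leftrightarrow s_e$ and under $x_{e'}\leftrightarrow s_{e'}$.

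Averaging $u_eu_{e'}$ over these swaps gives one quarter of the square of the mixed difference of $F$. Hence $\mathbb E[k_{ee'}(s_e,s_{e'})u_eu_{e'}]\ge0$.

Let $\tilde s$ be a conditionally independent copy of $s$, integrated by $\tilde{\mathbb E}$, and write $\Delta=\Delta_{ee'}(x;\cdot,\cdot)$. Then
$$k_{ee'}(s_e,s_{e'})=\frac{e^{\Delta(s_e,s_{e'})}\,\tilde{\mathbb E}e^{\Delta(\tilde s_e,\tilde s_{e'})}}{\tilde{\mathbb E}e^{\Delta(s_e,\tilde s_{e'})}\,\tilde{\mathbb E}e^{\Delta(\tilde s_e,s_{e'})}}.$$
So $k_{ee'}-1$ is a signed sum of four averages of $\Delta$, plus $O(d_{ee'}^2)$. The off-diagonal matrix $(k_{ee'}-1)$ therefore has norm at most $4\delta_0+C\delta_0^2\le1/4$, for small $\delta_0$.

It follows that $\mathbb E(LF)^2\ge\mathcal D/2$, so $L$ has no spectrum in $(0,1/2)$. Its kernel consists of the constants, since the law is equivalent to a product measure. ∎

**Lemma A.2.** *Let $\mathbf W(x)$ be a real symmetric matrix of order at most $C_0n$, with off-diagonal entries $x_e/\sqrt n$ for $e\in\mathcal E$ and all other entries fixed. Let $H=n\operatorname{tr}\log(\mathbf W-z)$ with $0<\eta=|\Im z|\le1$. For $n\ge n_0(\eta,K)$, the two bounds in Lemma A.1 hold with $C(K,C_0)\eta^{-6}$ in place of $\delta_0$.*

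*Proof.* For $e=\{i,j\}$, let $\mathbf E_e$ have columns $\mathbf e_i,\mathbf e_j$. Put $\mathbf G_{ee'}=\mathbf E_e^\top\mathbf G\mathbf E_{e'}$ and $\boldsymbol\Pi=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. With $\alpha_e=(a_e-x_e)/\sqrt n$, define
$$\mathbf T_e=(\mathbf I+\alpha_e\boldsymbol\Pi\mathbf G_{ee})^{-1}\alpha_e\boldsymbol\Pi,$$
and define $\widetilde{\mathbf T}_e$ in the same way from $b_e$. These matrices have norm $O(n^{-1/2})$ and diagonal entries $O(1/(n\eta))$. The Woodbury and determinant formulas give
$$\Delta_{ee'}=n\log\det(\mathbf I-\mathbf M_{ee'}),\qquad\mathbf M_{ee'}=\mathbf T_e\mathbf G_{ee'}\widetilde{\mathbf T}_{e'}\mathbf G_{e'e}.$$
The branch is fixed by continuity from $a=b=x$.

Fix $e$ and put $g_k=|\mathbf E_e^\top\mathbf G\mathbf e_k|$, so that $\sum_kg_k^2\le2\eta^{-2}$. For $e'=\{k,l\}$, uniformly in $a$ and $b$,
$$n\|\mathbf M_{ee'}\|\le C\{g_kg_l+n^{-1/2}\eta^{-1}(g_k^2+g_l^2)\}.$$
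The squares of these bounds sum over $e'$ to at most $C\eta^{-6}$. This proves the second assertion. It also shows that the remainder in $\Delta_{ee'}=-n\operatorname{tr}\mathbf M_{ee'}+O(n\|\mathbf M_{ee'}\|^2)$ has absolute row sums at most $C\eta^{-6}/n$. Its Frobenius norm is therefore at most $C\eta^{-6}$.

For unit vectors $u,v$, put $\mathbf B=\sum_eu_e\mathbf E_e\mathbf T_e\mathbf E_e^\top$ and $\widetilde{\mathbf B}=\sum_ev_e\mathbf E_e\widetilde{\mathbf T}_e\mathbf E_e^\top$. Treating diagonal and off-diagonal entries separately, we find that both have squared Frobenius norm at most $C/(n\eta^2)$. Hence
$$\Big|\sum_{e,e'}u_ev_{e'}\,n\operatorname{tr}\mathbf M_{ee'}\Big|=n|\operatorname{tr}\mathbf B\mathbf G\widetilde{\mathbf B}\mathbf G|\le C\eta^{-4}.$$
Removing the terms $e=e'$ costs at most $C\eta^{-2}$. ∎

**Lemma A.3.** *Let $\mathbf y_1,\dots,\mathbf y_4$ be independent centred vectors of dimension $O(n)$ with uniformly bounded coordinates. Suppose that each satisfies $\operatorname{Var}F\le2\sum_k\mathbb E\operatorname{Var}_kF$. Let $\mathbf M_1,\dots,\mathbf M_r$ be real symmetric matrices of bounded norm, with $r$ fixed. Then the array $b_{ij}^a=n^{-1/2}\mathbf y_i^\top\mathbf M_a\mathbf y_j$, $i<j$, is tight. Every limit law is centred Gaussian, with independent blocks for different pairs $\{i,j\}$.*

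*Proof.* Applying the Poincaré inequality to linear and then quadratic functions gives
$$\|\operatorname{Cov}\mathbf y_i\|\le C,\qquad\operatorname{Var}(\mathbf y_i^\top\mathbf B\mathbf y_i)\le C\|\mathbf B\|_F^2,\qquad\mathbb E(\mathbf v^\top\mathbf y_i)^4\le C|\mathbf v|^4.\tag{A.1}$$
In particular, $b$ is bounded in $L^2$.

Let $L=\sum_k(1-\mathbb E_k)$ act on functions of $\mathbf y=\mathbf y_1$, and put $\boldsymbol\xi=L^{-1}\mathbf y$ coordinatewise. Let $\delta_k$ denote the increment when coordinate $k$ is resampled from its conditional law. For deterministic $\mathbf v$,
$$\mathbb E[(\mathbf v^\top\mathbf y)F]=\frac12\sum_k\mathbb E[(\mathbf v^\top\delta_k\boldsymbol\xi)\,\delta_kF],\qquad\sum_k\mathbb E(\mathbf v^\top\delta_k\boldsymbol\xi)^2\le C|\mathbf v|^2.$$
Let $\mathbf T(\mathbf y)$ have $k$-th column $\frac12\mathbb E[\delta_k\boldsymbol\xi\,\delta_ky_k\,|\,\mathbf y]$. Then $\mathbb E\|\mathbf T\|_F^2\le Cn$.

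Take $F=\varphi(b)$, where $\varphi$ has bounded derivatives up to order three. Conditionally on the other vectors, use $\mathbf v=n^{-1/2}\mathbf M_a\mathbf y_2$ and expand $\delta_kF$ to first order. The remainder is at most $Cn^{-1}\sum_{j\ge2,\,a'}(\mathbf M_{a'}\mathbf y_j)_k^2$. By Cauchy–Schwarz and (A.1),
$$\mathbb E[b_{12}^a\varphi(b)]=\frac1n\sum_{j\ge2}\sum_{a'}\mathbb E\big[\mathbf y_2^\top\mathbf M_a\mathbf T\mathbf M_{a'}\mathbf y_j\ \partial_{1j}^{a'}\varphi(b)\big]+O(n^{-1/2}).$$
Now condition on $\mathbf y$ and use (A.1). The terms with $j\ne2$ are $O(n^{-1/2})$. For $j=2$ we may replace the normalized quadratic form, with the same error, by
$$T_{aa'}(\mathbf y)=n^{-1}\operatorname{tr}(\mathbf M_a\mathbf T\mathbf M_{a'}\operatorname{Cov}\mathbf y_2),$$
which is bounded in $L^2$.

Put $u(\mathbf y)=\mathbb E[\partial_{12}^{a'}\varphi(b)\,|\,\mathbf y]$. Since the other vectors are centred with bounded covariance, $|\nabla u|\le Cn^{-1/2}$ and $|\partial_k^2u|\le C/n$. By (5.6), $\operatorname{Var}u=O(1/n)$. Therefore
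$$\mathbb E[b_{12}^a\varphi(b)]=\sum_{a'}\mathbb ET_{aa'}\;\mathbb E\,\partial_{12}^{a'}\varphi(b)+O(n^{-1/2}).$$
The same argument applies to every pair. Taking $\varphi(b)=e^{i\zeta\cdot b}$ shows that any limiting characteristic function $\psi$ satisfies $\nabla\psi(\zeta)=-\mathbf C\zeta\,\psi(\zeta)$, where $\mathbf C$ is block diagonal. Integration along rays gives $\psi(\zeta)=\exp(-\zeta^\top\mathbf C\zeta/2)$. ∎

**Lemma A.4.** *Under (A), (B) and (C), $F^{\mathbf A_n}$ is exponentially tight at speed $n^2$. For every $\delta>0$ there are $M,a_\delta>0$ such that, for large $n$, the following bounds hold with probability at least $1-e^{-a_\delta np}$:*
$$\|\mathbf X^\top\boldsymbol\Sigma^2\mathbf X-(\operatorname{tr}\boldsymbol\Sigma^2)\mathbf I\|_{\rm tr}\le\delta np,\qquad|\mathbf X^\top\boldsymbol\Sigma\mathbf d|\le\delta p\sqrt n,$$
$$\sum_a|\mathbf v_a|^2\mathbf 1_{\{|\mathbf v_a|>M\sqrt n\}}\le\delta np,\qquad\sup_{\|\boldsymbol\Theta\|\le1}\sum_e(\boldsymbol\Sigma\mathbf X\boldsymbol\Theta)_e^2\,\mathbf 1_{\{|(\boldsymbol\Sigma\mathbf X\boldsymbol\Theta)_e|>M\}}\le\delta np.$$

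*Proof.* We use two standard inequalities for a vector $\mathbf x$ of independent centred bounded variables. The Hanson–Wright inequality (Rudelson and Vershynin, 2013) bounds the probability that $\mathbf x^\top\mathbf B\mathbf x$ deviates from its mean by $u$ by $2\exp\{-C^{-1}\min(u^2/\|\mathbf B\|_F^2,u/\|\mathbf B\|)\}$. Talagrand's (1996) inequality bounds the corresponding probability for a convex $1$-Lipschitz function by $Ce^{-u^2/C}$.

The first inequality and a $1/2$-net of the spectral unit ball give, for $k=1,2$,
$$\mathbb P\big(\|\mathbf X^\top\boldsymbol\Sigma^k\mathbf X-(\operatorname{tr}\boldsymbol\Sigma^k)\mathbf I\|_{\rm tr}>u\big)\le2\cdot5^{n^2}\exp\{-C^{-1}\min(u^2/(np),u)\}.$$
The choice $k=1$, $u=Ln\tau$ with $L$ large gives exponential tightness. The choice $k=2$, $u=\delta np$ gives the first bound. The second follows from Talagrand's inequality, since $|\mathbf X^\top\boldsymbol\Sigma\mathbf d|$ is convex and $C\sqrt p$-Lipschitz, with mean $O(\sqrt{np})$.

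The last two sums are at most four times the squared Frobenius distances from $\boldsymbol\Sigma\mathbf X$ to the matrices with row norms at most $M\sqrt n/2$, and from $\boldsymbol\Sigma\mathbf X\boldsymbol\Theta$ to $[-M/2,M/2]^{p\times n}$. Both distances are convex and $C$-Lipschitz in $\mathbf X$. By fourth moment bounds, their means are at most $C\sqrt{np}/M$. The second is $C\sqrt{np}$-Lipschitz in $\boldsymbol\Theta$ for the spectral norm. Talagrand's inequality and a net of size $C_\delta^{n^2}$ complete the proof. ∎

**Lemma A.5.** *$F^{\mathbf G_\kappa}$ is exponentially tight and satisfies the LDP with speed $n^2$ and good rate function $\mathcal I_\kappa$.*

*Proof.* Exponential tightness follows from chi-square bounds for $\operatorname{tr}\mathbf G_\kappa^2$.

*The case $\kappa\le0$.* Put $r=(1+\kappa/2)^{1/2}$. Write $\mathbf G_0=\mathbf O+\xi\mathbf I+\mathbf D$, where $\mathbf O$ is off-diagonal and $\mathbf D$ is diagonal and traceless. The three parts are independent, and we may take $\mathbf G_\kappa=\mathbf O+r\xi\mathbf I+r\mathbf D$.

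The ESD of $\widetilde{\mathbf G}=\mathbf O+r\xi\mathbf I+\mathbf D$ is that of $\mathbf G_0$, translated by $r-1$ times its mean. This map is continuous on sets with bounded second moment. By (G1) and contraction, $F^{\widetilde{\mathbf G}}$ satisfies the LDP with rate (2.2).

Put $r_n=\max(r,1/n)$. Replacing $r\mathbf D$ by $r_n\mathbf D$ gives an exponentially equivalent ESD, and the density of $r_n\mathbf D$ is at most $n^n$ times that of $\mathbf D$. This transfers the upper bound to $\mathbf G_\kappa$.

For the lower bound, orthogonal invariance gives $\mathbb E[\|\mathbf D\|_F^2\,|\,F^{\widetilde{\mathbf G}}]\le2n^{-1}\operatorname{tr}\widetilde{\mathbf G}^2$. The event $\operatorname{tr}\widetilde{\mathbf G}^2\le n^{3/2}$ fails with superexponentially small probability. On it, $\|\mathbf D\|_F^2\le4\sqrt n$ with conditional probability at least $1/2$. In that case $d(F^{\widetilde{\mathbf G}},F^{\mathbf G_\kappa})\to0$ by the Hoffman–Wielandt inequality, which transfers the lower bound.

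*The case $\kappa>0$.* Write $\mathbf G_\kappa=\mathbf G_0+\mathbf D$, where $\mathbf D$ is independent of $\mathbf G_0$ and has i.i.d. $\mathcal N(0,\kappa/n)$ diagonal entries. The ESD of $\mathbf D$ satisfies the LDP with rate $\int x^2d\rho/(2\kappa)$. The upper bound is a chi-square estimate, and the lower bound follows by shifting the means.

For a bounded $d$-Lipschitz function $\mathcal F$, put
$$\lambda_n(\mathbf D)=n^{-2}\log\mathbb E\big[e^{n^2\mathcal F(F^{\mathbf G_0+\mathbf D})}\,\big|\,\mathbf D\big].$$
Changing one diagonal entry by $a$ moves the ESD by at most $\min(|a|,1)/n$ in the metric $d$. Thus the $\lambda_n$ are equicontinuous functions of $F^{\mathbf D}$. By (G2), Varadhan's lemma and clipping, $\lambda_n(\mathbf D_n)\to\lambda(\rho)$ whenever $F^{\mathbf D_n}\to\rho$. The function $\lambda$ is continuous, and $\lambda(\rho)=\sup_\mu\{\mathcal F(\mu)-\mathcal I(\mu|\rho)\}$ for compactly supported $\rho$.

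A second application of Varadhan's lemma gives
$$n^{-2}\log\mathbb Ee^{n^2\mathcal F(F^{\mathbf G_\kappa})}\to\sup_\rho\Big\{\lambda(\rho)-\frac1{2\kappa}\int x^2d\rho\Big\}.$$
By clipping, the supremum may be restricted to compactly supported $\rho$. Bryc's theorem gives the LDP, with rate the envelope of (2.3). ∎

## Appendix B. Proofs of the Corollaries and Applications

**Proof of Corollary 3.1.** By (5.4), $\lambda(u)=\Lambda(uf)$ is convex and continuously differentiable near zero, with $\lambda'(u)=\int f\,d\mu_{uf}$.

Let $\psi$ be $f$ minus its $L^2(\sigma_c)$-projection onto the polynomials of degree at most two. For small $|v|$, the measure $(1+v\psi)\sigma_c$ lies in $\mathcal P$ and has $s=1$. Its rate is a non-negative quadratic polynomial in $v$ that vanishes at zero, so it is $O(v^2)$. Since $\int f\psi\,d\sigma_c>0$, we get $\lambda(u)>u\lambda'(0)$ for $u>0$.

Hence every $a$ slightly above $\lambda'(0)$ equals $\lambda'(u)$ for a small $u>0$. The minimum in the corollary is then $I(\mu_{uf})=ua-\lambda(u)$. Chernoff's inequality gives the upper bound. For the lower bound, apply (3.2) at a level $a'>a$ and let $a'\downarrow a$, using the continuity of the Legendre transform of $\lambda$. ∎

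**Proof of Corollary 3.2.** Put $k(x,y)=T'(x)^{-1}\partial_x\log T[x,y]$, so that
$$\frac1{T(x)-T(y)}=\frac1{T'(x)(x-y)}+k(x,y).$$
Apply (5.2) for $\sigma_c$, where $V'(x)=x$, to the function $(\phi\circ T)/T'$. This shows that the left side of (5.2) for $\mu$ equals $\int(x-f_0'(x))\phi\,d\mu$, where $f_0(0)=0$ and
$$f_0'(T(x))=T(x)-\frac x{T'(x)}-2\int k(x,y)\,d\sigma_c(y)-(c-1)k(x,0).$$
In model (S) we have used $\int k(0,y)\,d\sigma_c(y)=0$, which follows from parity.

Let $f$ be $f_0$ times a fixed even cutoff equal to one on $[-\sqrt c-2,\sqrt c+2]$. Then $\|f\|_*\le C\|u\|_{C^{10}}$. The choices $\phi=1$ and $\phi=x$ give $\int f'd\mu=0$ and $\beta=0$. So $\mu$ is stationary for $f$ with $Q=P$, and Proposition 5.2 gives $\mu=\mu_f$. ∎

**Proof of Proposition 4.1.** Put $f(x)=g(x^2/c)$. Then $\mathcal L_n=\int f\,d\hat\mu_n+o(1)$ uniformly in $\mathbf X$.

For small $u$, let $c'=c-2u$, and let $\mu$ be the dilation of $\sigma_{c'}$ with second moment $c$. On its support, $uf'(x)=2ux/c-2u/x$. Thus, for the test function $uf$, we have $s=1$, $\beta=0$ and $V'(x)=(c'/c)x+2u/x$. Equation (5.2) reduces to the equation satisfied by the dilated $\sigma_{c'}$, and (a) holds with $Q=P$. Hence $\mu=\mu_{uf}$.

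The logarithmic moment of the Marchenko–Pastur law gives $\int f\,d\mu=F_1(c')$. Therefore $\Lambda(uf)=\frac12\int_{c'}^cF_1(y)\,dy$. The proof of Corollary 3.1 gives the exponent $uF_1(c')-\Lambda(uf)$, which is continuous in the level. ∎

**Proof of Proposition 4.2.** Let $R(v)$ be the stated minimum, which is continuous and increasing, and put $\kappa=\nu_4-3$. For $\mathbf G_\kappa$ we have
$$V_L\le n^{-1}\operatorname{tr}\mathbf G_\kappa^2=2n^{-2}\chi^2_{n(n-1)/2}+(2+\kappa)n^{-2}\chi^2_n,$$
with independent chi-square variables. Their tail estimates give the upper bound with exponent $R(v)$.

For the lower bound, take $v<v'<L^2/9$ and let $w$ be a minimizer for $R(v')$. Change the off-diagonal variance to $w/n$, and give the diagonal entries alternating means $\pm\sqrt{v'-w}$. The relative entropy of this change is $n^2(R(v')+o(1))$. Under the new law, the matrix has norm at most $2\sqrt w+\sqrt{v'-w}+o_p(1)$, which is less than $L$ with probability tending to one. So $V_L\to v'$ in probability. Letting $v'\downarrow v$ proves the claim for $\mathbf G_\kappa$.

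The statistic $V_L$ is a continuous function of the ESD. Theorem 3.2, Lemma A.5 and the continuity of $R$ transfer the claim to $\mathbf A_n$. ∎
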